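\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\name}{\textsc}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\begin{document}

\title[Transference and Strong Property (T)]{Transference for Unbounded
Representations and Strong Property (T) over Polynomial Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $n\ge 6^k$. We prove that
$\SL_n(\F[t_1,\dots,t_k])$ has Lafforgue's strong property (T) with respect to
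every class of Banach spaces of nontrivial type. For $k\ge2$ this is new already
for Hilbert spaces. The analytic input is a transference principle for
representations of exponential growth, applied to Heisenberg subgroups and combined
with an induction on the number of variables. As a consequence, every affine action
of these groups on a space of nontrivial type has a fixed point, provided its linear
part has small exponential growth.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Strong property (T) was introduced by \name{Lafforgue} \cite{Laf08,Laf09} as an
obstruction in his work on the Baum--Connes conjecture. Let $\Gamma$ be a finitely
generated group with word length $\ell$, and let $\calE$ be a class of Banach spaces.
Given $\omega>0$ and $C\ge1$, consider all representations $\pi$ of $\Gamma$ on
spaces $X\in\calE$ such that
\begin{equation}\label{e.growth}
\norm{\pi(g)}\le Ce^{\omega\ell(g)}\qquad(g\in\Gamma).
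\end{equation}
Let $\calA$ be the completion of $\C[\Gamma]$ for the norm $\sup_\pi\norm{\pi(f)}$,
and let $\eps:\calA\to\C$ be the trivial character. The group has \emph{strong
property (T) with respect to $\calE$} if there is $\omega>0$ such that, for every
$C$, some $P\in\calA$ satisfies $\eps(P)=1$ and $gP=Pg=P$ for all $g\in\Gamma$.
Each $\pi(P)$ is then a projection onto the invariant vectors. The whole difficulty
is that $\omega$ must not depend on $C$.

Strong property (T) holds for simple groups of higher rank over local fields and for
their lattices, by work of \name{Lafforgue}, \name{Liao} \cite{Lia14}, \name{de Laat}
and \name{de la Salle} \cite{dLdlS15,dlS19}. \name{L\'ecureux}, \name{de la Salle}
and \name{Witzel} \cite{LSW} added the undistorted lattices of
$\tilde A_2$-buildings, and \name{Yao} \cite{Yao} recently treated $\SL_3(\mathbb R)$
for all classes of nontrivial type. We shall use the following case of
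\cite[Theorem 1.4]{dlS19}.

\begin{thm}{\bf (de la Salle \cite{dlS19})}\label{t.dls}\\
Let $m\ge3$, let $\calE$ be a class of nontrivial type, and let $\ell$ be any length
function on $\SL_m(\F[t])$. There are $\omega,\tau,c>0$ and finitely supported
probability measures $\mu_\nu$ with the following property. For every $\pi$
satisfying \eqref{e.growth} on a space in $\calE$ there is an operator $P_\pi$ such
that $\norm{\pi(\mu_\nu)-P_\pi}\le cC^2e^{-\tau\nu}$ and
$\pi(g)P_\pi=P_\pi\pi(g)=P_\pi$ for all $g$.
\end{thm}

The proof induces from the lattice to $\SL_m(\F(\!(1/t)\!))$. With two or more
variables there is no such ambient group, and one enters the realm of the
\emph{universal lattices}, the special linear groups over polynomial rings
\cite{Sha99}. These have Kazhdan's property (T) by results of \name{Shalom} and
\name{Vaserstein}, see \cite{Sha06,EJ10}. In sufficiently high rank their isometric
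actions have fixed points on $L^p$-spaces, by \name{Mimura} \cite{Mim11}, and on
uniformly convex spaces, by \name{Oppenheim} \cite{Opp}. Whether they have strong
property (T) has, to our knowledge, remained open, even for $\F[s,t]$ and Hilbert
spaces. We answer this question in positive characteristic and large rank.

\begin{thm}{\bf (Strong Property (T))}\label{t.main}\\
Let $R$ be a commutative unital $\F$-algebra generated by $k\ge1$ elements, and let
$n\ge6^k$. Then the elementary group $\EL_n(R)$ has strong property (T) with respect
to every class of Banach spaces of nontrivial type.
\end{thm}

For $R=\F[t_1,\dots,t_k]$ one has $\EL_n(R)=\SL_n(R)$ by \name{Suslin}'s theorem
\cite{Sus77}.

We state one estimate in the form of \name{Haase}'s transference principle for unbounded groups
\cite{Haa09}. One embeds $X$ into a vector-valued $L^p$-space by a weighted orbit
map, convolves there, and integrates back. The growth of the representation then
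appears only as a weight, which the convolution operator has to overcome. We apply
this only to finite Heisenberg subgroups, where it is classical. The gain is exponential in the rank of the
commutator form, and the loss is exponential in the diameter of the subgroup.

In one variable rank and diameter are comparable. In several variables the obvious
subgroups that detect all relevant characters are too large, and summing the
estimates fails. We therefore use the estimate for a single, well-placed set of
characters, inside an operator that commutes with the corresponding idempotent.
Iteration turns smallness into exact vanishing. Exact vanishing can be conjugated by
arbitrarily long elements at no cost, and this reaches the other characters.

Several ingredients are due to others. The factorisation in the proof of Theorem
\ref{t.heis} is \name{Lafforgue}'s fast Fourier transform argument \cite{Laf09}.
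Heisenberg subgroups are used for related purposes in \cite{EJ10,Opp23,dLdlS23}.
The study of characters of a unipotent subgroup under its normaliser goes back, in
this context, to \name{Burger} \cite{Bur91} and \name{Shalom} \cite{Sha99}. Spectral
descriptions of Kazhdan projections can be found in \cite{DN19}.

\smallskip

Section \ref{s.prelim} collects the facts on Kazhdan projections that we need, and
Section \ref{s.trans} contains the transference principle and the Heisenberg
estimate. In Section \ref{s.ex} we construct Kazhdan projections for some classes of
subgroups. Section \ref{s.var} deals with the adjunction of a variable. The proof of
Theorem \ref{t.main} is completed in Section \ref{s.el}.

\bigskip

\noindent{\em Notation}\\
Strong property (T) passes to quotients, so from now on $R=\F[t_1,\dots,t_k]$ and
$\Gamma=\EL_n(R)$. We write $e_{ij}(f)$ for the elementary matrices, and $\ell$ is
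the word length for the generators $e_{ij}(\pm1)$, $e_{ij}(\pm t_a)$. The letter $S$
denotes a subring generated by some of the variables.

\emph{Blocks} are subsets of $\{1,\dots,n\}$. The group $\EL_I(S)$ is generated by
the $e_{ij}(S)$ with $i,j\in I$. For disjoint blocks $I,K$ and an additive subgroup
$F\subset R$, the abelian group generated by the $e_{ij}(F)$ with $i\in I$, $j\in K$
is denoted by $U_{IK}(F)$. For a finite subgroup $G$ we put
$[G]:=\abs{G}^{-1}\sum_{g\in G}g$. The map $f\mapsto\check f$ is the linear extension
of $g\mapsto g^{-1}$.

\section{Kazhdan Projection Prelims}\label{s.prelim}

Let $\mathrm e(a):=\exp(2\pi ia/p)$ for $a\in\F$. For $h\ge2$ let $\calE_h$ be the
class of complex Banach spaces $X$ for which the operator
\[
\mathcal Ff(y):=p^{-h}\sum_{x\in\F^h}\mathrm e(x\cdot y)f(x)
\]
has norm at most $1/2$ on $\ell^2(\F^h;X)$. By \name{Bourgain}'s Hausdorff--Young
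inequality \cite{Bou82}, in the form used in \cite{Laf09}, every class of nontrivial
type lies in some $\calE_h$. The class $\calE_h$ contains the Hilbert spaces and is
closed under duals and $\ell^2$-sums. It has nontrivial type, since
$\norm{\mathcal F}=1$ for $X=\ell^1(\F^h)$.

We fix $h$ and let $\calA$ be the algebra associated with $\calE_h$, $\omega$ and
$C$. The number $\omega$ is chosen in Section \ref{s.trans}. The number $C\ge1$ is
arbitrary, and all later constants may depend on it. Both $g\mapsto g^{-1}$ and the
transposition of matrices extend to isometric anti-automorphisms of $\calA$. A
\emph{module} is a unital Banach left $\calA$-module.

For a subgroup $G\le\Gamma$ let $\calA(G)$ be the closure of $\C[G]$ in $\calA$. If
$\xi$ is a $G$-fixed vector in a module and $T\in\calA(G)$, then $T\xi=\eps(T)\xi$.
We say that $T\in\calA$ \emph{absorbs} $G$ if $gT=Tg=T$ for all $g\in G$. We call $G$
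\emph{rigid} if there is $P_G\in\calA(G)$ with $\eps(P_G)=1$ and $gP_G=P_G$ for all
$g\in G$. Our aim is to show that $\Gamma$ is rigid.

\begin{lemma}\label{l.basic}
\begin{itemize}
\item[a)] If $G$ is rigid, then $P_G$ is unique, idempotent, and absorbs $G$.
Moreover $\check P_G=P_G$ and $P_{gGg^{-1}}=gP_Gg^{-1}$ for $g\in\Gamma$. In
particular, $P_G$ commutes with the normaliser of $G$.
\item[b)] Let the rigid group $H$ normalise the group $V$. Suppose that
$E\in\calA(HV)$ satisfies $\eps(E)=1$ and $vE=E$ for all $v\in V$. Then $HV$ is
rigid and $P_{HV}=P_HE$.
\item[c)] If $G=G_1G_2$ and all three groups are rigid, then $P_G=P_{G_1}P_{G_2}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $P$ and $P'$ are as in the definition, then $\check Pg=\check P$ for $g\in G$,
and hence $\check P=\check PP'=P'$. This gives a). For b) note that the $V$-fixed
elements of $\calA$ form a closed $H$-invariant subspace. For c), approximate $P_G$
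by combinations of products $g_1g_2$ to obtain
$P_G=P_{G_1}P_GP_{G_2}=P_{G_1}P_{G_2}$.
\end{proof}

A \emph{backward orbit of $T$ of rate $c$} is a sequence $(\xi_\nu)_{\nu\ge0}$ in a
module such that $\xi_\nu=T\xi_{\nu+1}$ and $\norm{\xi_\nu}=O(c^\nu)$. Every tail of
such a sequence is again one.

\begin{lemma}{\bf (Rigidity Criterion)}\label{l.crit}\\
Let $T\in\calA(G)$ with $\eps(T)=1$, and let $c>1$. Suppose that in every module
every backward orbit of $T$ of rate $c$ starts with a $G$-fixed vector. Then $G$ is
rigid.
\end{lemma}

\begin{proof}
Let $\lambda$ be a boundary point of the spectrum of $T$ in $\calA(G)$, with
$\abs\lambda>1/c$. There are $a_j$ of norm one with $(T-\lambda)a_j\to0$. They define
an eigenvector $\xi\ne0$ in the module $\ell^\infty(\calA)/c_0(\calA)$. The
hypothesis applies to $(\lambda^{-\nu}\xi)$, so $\xi$ is $G$-fixed and $\lambda=1$.

The connected unbounded set $\{\abs\lambda>1/c\}\setminus\{1\}$ is therefore disjoint
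from the spectrum. Let $P$ be the Riesz idempotent of $T$ at $1$; then $\eps(P)=1$.
The inverse powers of $TP$ in $P\calA(G)P$ grow subexponentially, so they form a
backward orbit of rate $c$ starting with $P$. Hence $P$ is $G$-fixed.
\end{proof}

Let $V=U_{IK}(S)$. We identify a character of $V$ with a matrix $\chi=(\chi_{ij})$
of $\F$-linear functionals on $S$, and $\C[V]$ with the algebra of locally constant
functions on the compact group $\widehat V$. For a subset $W$ of a module, the
\emph{support} $\Sigma(W)\subset\widehat V$ is the common zero set of the elements of
$\C[V]$ that annihilate $W$. By compactness, an element of $\C[V]$ annihilates $W$
if and only if it vanishes on $\Sigma(W)$. If $g$ normalises $V$ and $gW=W$, then
$\Sigma(W)$ is invariant under conjugation by $g$.

For $r\ge1$ and a variable $t$, a functional is called \emph{$(t,r)$-leading} if it
vanishes at $1,t,\dots,t^{r-1}$ but not at $t^r$. Let $q_r(t)$ be the product of all
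monic polynomials in $t$ of degree at most $r$. The $q_r(t)$, where $t$ runs through
the variables of $S$, generate an ideal $J_r(S)$ of finite index in $S$.

\begin{lemma}\label{l.lead}
Let $\psi_0,\psi$ be functionals on $S$. Suppose that
$f\mapsto\psi_0(f)+\psi(gf)$ is not $(t,r)$-leading for any $g\in S$ and any variable
$t$ of $S$. Then $\psi$ vanishes on $J_r(S)$.
\end{lemma}

\begin{proof}
Fix $t$. The restrictions of the functionals $\psi(g\,\cdot)$ to the polynomials in
$t$ of degree at most $r$ form a subspace of the dual, which is proper by hypothesis.
So there is a nonzero polynomial $q(t)$ of degree at most $r$ with $\psi(qS)=0$, and
$q$ divides $q_r(t)$.
\end{proof}

Finally, we record two known results.

\begin{lemma}\label{l.known}
Let $\abs I\ge4$.
\begin{itemize}
\item[a)] $\EL_I(S)$ has Kazhdan's property (T).
\item[b)] If $J$ is an ideal of finite index in $S$, then the $e_{ij}(J)$ with
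$i,j\in I$ generate a subgroup of finite index in $\EL_I(S)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a) see \cite[Theorem 1.1]{EJ10}. By a theorem of \name{Tits} \cite{Tit76}, the
subgroup in b) contains the normal closure of the $e_{ij}(J^2)$. The quotient by this
normal closure is an image of the Steinberg group of the finite ring $S/J^2$. That
group is perfect, and by \cite{vdK77} it is a central extension of a finite group. So
it is finite by Schur's theorem.
\end{proof}

\section{The Transference Principle}\label{s.trans}

The following is the factorisation from \cite[Theorems 3.1 and 3.2]{Haa09}, written
for a discrete group. For compact subgroups compare \cite[Section 3]{dlS19}. Left
convolution with $f$ on $\ell^2(\Gamma;X)$ is denoted by $L_f$.

\begin{thm}{\bf (Transference Principle)}\label{t.trans}\\
Let $\pi$ be a representation on $X$ satisfying \eqref{e.growth}. Let
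$\varphi,\psi,f\in\C[\Gamma]$ and put $w(u):=\sum_g\varphi(g)\psi(u^{-1}g)$. Then the
pointwise product $wf$ satisfies
\[
\norm{\pi(wf)}\le C^2\,\|\varphi e^{\omega\ell}\|_2\,\|\psi e^{\omega\ell}\|_2\,
\norm{L_f}.
\]
In particular, if $f$ is supported in a finite subgroup $G$ on which $\ell\le\rho$,
then $\norm{\pi(f)}\le C^2e^{2\omega\rho}\norm{L_f}$.
\end{thm}

\begin{proof}
For $x\in X$ put $\Phi(g):=\psi(g)\pi(g^{-1})x$. Then
\[
\sum_g\varphi(g)\pi(g)(L_f\Phi)(g)
=\sum_{g,u}\varphi(g)f(u)\psi(u^{-1}g)\pi(u)x=\pi(wf)x,
\]
and the Cauchy--Schwarz inequality gives the first claim. For the second take
$\varphi=\psi=\abs G^{-1/2}\mathbf 1_G$, so that $w=\mathbf 1_G$.
\end{proof}

To apply this we need to know word lengths. For a variable $s$ and $j\ne j'$ let
$g_{jj'}(s)\in\Gamma$ be the matrix
$\left(\begin{smallmatrix}s&1\\-1&0\end{smallmatrix}\right)$ placed in the rows and
columns $j,j'$, in this order. It has length at most $4$, and for the $j$-th unit row
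$\delta_j$,
\begin{equation}\label{e.lead}
\delta_j\,g_{jj'}(s)^\beta=s^\beta\delta_j+(\text{terms of lower degree}).
\end{equation}

\begin{lemma}\label{l.horner}
There is $c=c(p)$ such that $\ell(e_{ij}(f))\le c(a+1)(b+1)$ whenever $f\in\F[t,s]$
has degree at most $a$ in $t$ and at most $b$ in $s$.
\end{lemma}

\begin{proof}
Choose $j'\ne i,j$. For a row $v$ supported in $\{j,j'\}$, let $u(v)$ be the identity
matrix with $v$ added to its $i$-th row. Then $g^{-1}u(v)g=u(vg)$ for
$g\in\EL_{\{j,j'\}}(R)$, whence
\[
u\Big(\sum_{\alpha\le a}v_\alpha g^\alpha\Big)
=u(v_0)\,g^{-1}u(v_1)\,g^{-1}\cdots g^{-1}u(v_a)\,g^{a}.
\]
By \eqref{e.lead}, the rows $\delta_jg_{jj'}(s)^\beta g_{jj'}(t)^\alpha$ and
$\delta_{j'}g_{j'j}(s)^\beta g_{j'j}(t)^\alpha$ with $\alpha\le a$, $\beta\le b$ form
a basis of the rows of bidegree at most $(a,b)$. Expand $f\delta_j$ in this basis and
apply the displayed formula, first in $t$ and then in $s$.
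\end{proof}

Put $c_1:=18c$ and $\gamma:=(\log2)/(4h)$. \emph{We now fix $\omega>0$} such that
$\omega\le\gamma/(2nc_1)$ and such that Theorem \ref{t.dls} applies, with the class
$\calE_h$ and the restriction of $\ell$, to the finitely many groups
$\EL_I(\F[t_a])=\SL_I(\F[t_a])$ with $\abs I\ge3$. These groups are then rigid. Note
that $\omega$ does not depend on $C$.

Let $t\ne s$ be variables, $r\ge h$ and $d\ge0$. (If $d=0$, the variable $s$ plays no
role.) Define
\begin{align*}
\Omega&:=\operatorname{span}\{t^\alpha s^\beta: \alpha<r,\ \beta\le d\},\\
\Omega^-&:=\operatorname{span}\{t^\alpha s^\beta: \alpha\le2r,\ \beta<d,
\ \text{ or }\ \alpha<r,\ \beta=d\},\\
D_{ij}(t,r,d)&:=[U_{ij}(\Omega^-)]-[U_{ij}(\Omega^-+\F\,t^rs^d)].
\end{align*}
As a function of a character $\chi$, the idempotent $D_{ij}(t,r,d)$ is the indicator
of the event that $\chi_{ij}$ vanishes on $\Omega^-$ but not at $t^rs^d$.

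\begin{thm}{\bf (Heisenberg Estimate)}\label{t.heis}\\
Let $i,l,j$ be distinct and $D=D_{ij}(t,r,d)$. If one of $T_1,T_2\in\calA$ absorbs
$U_{il}(\Omega)$ and the other absorbs $U_{lj}(t\Omega)$, then
\[
\norm{T_1DT_2}\le p^hC^2e^{-\gamma r(d+1)}\norm{T_1}\norm{T_2}.
\]
\end{thm}

\begin{proof}
It suffices to estimate $f:=[U_{il}(\Omega)]\,D\,[U_{lj}(t\Omega)]$, since the
product in the opposite order is $\check f$. The support of $f$ lies in the finite
Heisenberg group $G$ on the indices $i,l,j$ in which the entries $(i,l)$, $(l,j)$
have bidegree at most $(r,d)$ and the entry $(i,j)$ has bidegree at most $(2r,2d)$.
On $G$ we have $\ell\le c_1r(d+1)$. By Theorem \ref{t.trans} and the choice of
$\omega$, it is enough to show that $f$ has norm at most $p^he^{-2\gamma r(d+1)}$ in
every isometric representation of $G$ on a space in $\calE_h$.

Let $z:=t^rs^d$. Decompose $D$ into at most $p^h$ central idempotents of norm at most
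one, according to the characters $\chi$ of $U_{ij}(\Omega^-+\sum_{a<h}\F\,t^az)$. We
work on the range of one of them. There $\chi$ is trivial on $\Omega^-$ and
nontrivial at $z$.

Order the monomials of $\Omega$ first by their degree in $s$ and then by their degree
in $t$. Choose $N=(d+1)\lfloor r/h\rfloor$ disjoint strings $b_1<\dots<b_N$, each
consisting of $h$ consecutive monomials of the same degree in $s$. Put
\[
X_a:=[U_{il}(\operatorname{span}b_a)],\qquad
Y_a:=[U_{lj}(\operatorname{span}\{z/\mu:\mu\in b_a\})].
\]
We have $e_{il}(x)e_{lj}(y)=e_{lj}(y)e_{il}(x)e_{ij}(xy)$, and
$\mu z/\mu'\in\Omega^-$ whenever $\mu<\mu'$. Thus $X_a$ commutes with $Y_{a'}$ for
$a<a'$, and so
\[
(X_N\cdots X_1)(Y_N\cdots Y_1)=(X_NY_N)\cdots(X_1Y_1).
\]
Within one string the commutators are scalars. They are given by a triangular
bilinear form with nonzero diagonal, so in suitable coordinates they equal
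$\mathrm e(x\cdot y)$ with $x,y\in\F^h$. Writing $u_x$, $v_y$ for the corresponding
group elements and $\mathbb E$ for averages, we get
\[
\norm{X_aY_a\xi}
=\Big\|\mathbb E_y\,v_y\,\mathbb E_x\,\mathrm e(x\cdot y)\,u_x\xi\Big\|
\le\tfrac12\norm\xi
\]
by the definition of $\calE_h$. Now $[U_{il}(\Omega)]$ is unchanged when multiplied
by $X_a$, and $[U_{lj}(t\Omega)]$ when multiplied by $Y_a$. Hence $f$ has norm at most
$p^h2^{-N}$, and $N\ge r(d+1)/(2h)$.
\end{proof}

\section{Some Classes of Rigid Subgroups}\label{s.ex}

We call the subring $S$ \emph{$m$-rigid} if, for all disjoint blocks $A,I$ with
$\abs A\ge2$ and $\abs I\ge m$, the group $\EL_I(S)U_{AI}(S)$ is rigid, and if
$\EL_I(S)$ is rigid whenever $\abs I\ge m$. By transposition, $\EL_I(S)U_{IA}(S)$ is
then rigid as well.

\begin{prop}\label{p.one}
For every variable $t$ the ring $\F[t]$ is $3$-rigid.
\end{prop}

\begin{proof}
We know that $H:=\EL_I(\F[t])$ is rigid. Fix $i\notin I$ and let $V_r\le U_{iI}(R)$
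consist of the matrices whose entries are polynomials in $t$ of degree at most $r$.
Pass from $V_{r-1}$ to $V_r$ one entry at a time. This writes $[V_{r-1}]-[V_r]$ as a
sum of $\abs I$ terms $[V']D_{ij}(t,r,0)$, with $V_{r-1}\le V'\le V_r$ and $j\in I$.

We have $\norm{[V']}\le Ce^{\omega nc_1r}\le Ce^{\gamma r/2}$. Theorem \ref{t.heis},
with any $l\in I\setminus\{j\}$, gives
$\norm{([V_{r-1}]-[V_r])P_H}=O(e^{-\gamma r/2})$. So $[V_r]P_H$ converges, and the
limit is fixed by $U_{iI}(\F[t])$. Lemma \ref{l.basic}\,b) shows that
$HU_{iI}(\F[t])$ is rigid, and it allows us to add further rows one by one.
\end{proof}

For $T\in\calA$, $c>0$ and a given module, let $W(T,c)$ be the space of all vectors
$\xi$ that can be written, for every $\nu$, as $\xi=T^\nu\eta_\nu$ with
$\norm{\eta_\nu}=O(c^\nu)$. It is invariant under every element of $\calA$ that
commutes with $T$. The next lemma is the step from smallness to exact vanishing.

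\begin{lemma}{\bf (Finite Level)}\label{l.level}\\
Let $i,i',j,l$ be distinct. Let $T=T_1T_2$, where one factor absorbs $U_{il}(S)$ and
the other absorbs $U_{lj}(S)$. Suppose that $T_1,T_2$ commute with $U_{ij}(S)$ and
that $T$ commutes with $U_{i'i}(S)$. Then $U_{i'j}(J_r(S))$ acts trivially on
$W(T,c)$, where $r$ depends only on $c\norm{T_1}\norm{T_2}$.
\end{lemma}

\begin{proof}
By Theorem \ref{t.heis} we can choose $r$ such that $c\norm{T_1DT_2}<1$ for
$D=D_{ij}(t,r,0)$ and every variable $t$ of $S$. Since $DT^\nu=(T_1DT_2)^\nu$, the
idempotent $D$ annihilates $W:=W(T,c)$.

Consider the support $\Sigma(W)$ with respect to $U_{\{i,i'\},j}(S)$. It contains no
$\chi$ for which $\chi_{ij}$ is $(t,r)$-leading. It is invariant under conjugation by
$e_{i'i}(g)$, $g\in S$, which replaces $\chi_{ij}$ by
$f\mapsto\chi_{ij}(f)+\chi_{i'j}(gf)$. By Lemma \ref{l.lead}, $\chi_{i'j}$ vanishes
on $J_r(S)$ for all $\chi\in\Sigma(W)$.
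\end{proof}

\begin{prop}{\bf (Jacobi Groups)}\label{p.jac}\\
Let $S$ be $m$-rigid, and let $A,I,A'$ be disjoint with $\abs A,\abs{A'}\ge2$ and
$\abs I\ge m$. Then the group $\EL_I(S)\,U_{AI}(S)\,U_{IA'}(S)\,U_{AA'}(S)$ is rigid.
\end{prop}

\begin{proof}
Let $T_1$ and $T_2$ be the projections of $\EL_I(S)U_{AI}(S)$ and
$\EL_I(S)U_{IA'}(S)$. Both commute with $\EL_A(S)$ and with $U_{AA'}(S)$. By Lemma
\ref{l.level} there is an ideal $J$ of finite index such that $U_{AA'}(J)$ acts
trivially on $W(T_1T_2,2)$ in every module. Choose a finite subspace $F$ with
$F+J=S$, and put $T:=T_1T_2[U_{AA'}(F)]$.

The last factor is an idempotent commuting with $T_1T_2$. Hence the terms of a
backward orbit of $T$ of rate $2$ lie in $W(T_1T_2,2)$ and are fixed by $U_{AA'}(F)$.
So they are fixed by $U_{AA'}(S)$. It follows that $T_2\xi_1$ is fixed by the normal
subgroup $U_{IA'}(S)U_{AA'}(S)$, and that $\xi_0=T_1T_2\xi_1$ is fixed by the whole
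group. Lemma \ref{l.crit} applies.
\end{proof}

\section{Adjoining a Variable}\label{s.var}

In this section and the next, $S$ is an $m$-rigid subring, with $m\ge4$, that
contains at least one variable, and $s$ is a variable not in $S$. We put
\[
O:=\F[s],\qquad\tilde S:=S[s],\qquad S_d:=S+Ss+\dots+Ss^d .
\]
For a subspace $F\subset S$ let $FO$ be the span of the products $fs^\beta$ with
$f\in F$. Our first task is to find a rigid group that contains root subgroups over
all of $\tilde S$.

Let $A,I,M,K$ be disjoint blocks with $\abs A\ge2$ and
$\abs I,\abs M,\abs K\ge m+1$. Write $I^+:=A\cup I$ and
\[
H:=\EL_I(S)U_{AI}(S),\qquad L:=\EL_K(O),\qquad Z:=U_{I^+K}(\tilde S).
\]
For $d\ge0$ and a finite subspace $F\subset S$ containing $1$ define
\[
G_x:=H\,U_{I^+M}(S_d),\qquad G_y:=L\,U_{MK}(FO),\qquad N:=\langle G_x,G_y\rangle .
\]
The commutators of $U_{I^+M}(S)$ and $U_{MK}(O)$ generate $Z$, so $Z\le N$.

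\begin{thm}\label{t.N}
For suitable $d$ and $F$ the group $N$ is rigid.
\end{thm}

\begin{proof}
The groups $H$ and $L$ are rigid and commute. So $\Lambda:=HL$ is rigid, with
$P_\Lambda=P_HP_L$. We proceed in four steps.

\smallskip
\emph{Step 1: auxiliary projections.}
Fix $i\in I$ and $j\ne j'$ in $K$. Put $I':=I\setminus\{i\}$ and
$K':=K\setminus\{j,j'\}$, and consider the subgroups
\[
H':=\EL_{I'}(S)U_{A\cup\{i\},I'}(S)\le H,\qquad
L':=\EL_{K'}(O)U_{K',\{j,j'\}}(O)\le L.
\]
Besides $G_x$ and $G_y$ we use the groups
\begin{align*}
G_x'&:=H'\,U_{I^+M}(S_d),& G_y'&:=L'\,U_{MK}(FO),\\
G_h&:=H\,U_{I^+K}(S_d),& G_v&:=L\,U_{I^+K}(FO).
\end{align*}
We claim that all six are rigid and that their projections, labelled in the same way,
satisfy
\begin{equation}\label{e.norms}
\norm{P_x'},\ \norm{P_h}\le c_0^{\,d+1},\qquad
\norm{P_y'},\ \norm{P_v}\le c(F).
\end{equation}
Here $c_0$ is independent of $d$ and $F$, and $c(F)$ is independent of $d$.

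For $d=0$ the group $G_x$ is rigid by Proposition \ref{p.jac}; let $Q$ be its
projection. By \eqref{e.lead}, $U_{I^+M}(S_d)$ is generated by the groups
$g^{-\beta}U_{I^+M}(S)g^\beta$, where $0\le\beta\le d$ and $g=g_{ab}(s)$ with
$a,b\in M$. These $g$ commute with $H$. By Lemma \ref{l.basic}\,b), $G_x$ is rigid,
and $P_x$ is the product over $(a,b)$ of the elements
\[
\prod_{\beta=0}^dg^{-\beta}Qg^\beta=(Qg^{-1})^{d+1}g^{d+1}.
\]
This gives a bound of the form $c_0^{\,d+1}$. The same argument applies to $G_x'$ and
$G_h$.

For $F=\F$ the groups $G_y$, $G_v$ are rigid by Proposition \ref{p.one}, and $G'_y$
is rigid by Proposition \ref{p.jac}. For general $F$ each of the three is generated
by finitely many conjugates of the group for $F=\F$. One conjugates by $e_{ab}(f)$
with $f\in F$ and $a,b\in M$ (for $G_v$: $a,b\in I^+$), and these elements commute
with $L$. Lemma \ref{l.basic}\,b) completes the proof of the claim.

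The groups $G_x'$ and $G_y'$ centralise $U_{ij}(\tilde S)$, because their generators
avoid column $i$ and row $j$. By Lemma \ref{l.basic}\,c),
\begin{equation}\label{e.prime}
P_x=P_x'P_H,\qquad P_y=P_y'P_L .
\end{equation}

\smallskip
\emph{Step 2: an exact vanishing.}
Put
\[
\Theta:=P_\Lambda P_hP_vP_\Lambda,\qquad T:=P_xP_y\Theta\in\calA(N).
\]
The element $P_x$ commutes with $L$, and $P_y$ commutes with $H$. Let $z\in Z$. Since
$z$ commutes with $U_{I^+M}(S_d)$, which is normalised by $H$, the element $P_xzP_H$
is unchanged by right multiplication with $G_x$. Hence $P_xzP_H=P_xzP_x$, and by
symmetry this equals $P_HzP_x$. So $P_x$ commutes with $P_\Lambda zP_\Lambda$, and in
the same way so does $P_y$. As $\Theta$ lies in the closed span of the
$P_\Lambda zP_\Lambda$, it commutes with $P_x$ and $P_y$. The elements $P_x$, $P_y$
preserve $\Lambda$-fixed vectors, so \eqref{e.prime} yields
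\begin{equation}\label{e.power}
T^\nu=(P_x'P_y')^\nu\,\Theta^\nu .
\end{equation}

We now choose the parameters, in this order. First take $r\ge h$ with
$c_0^2e^{-\gamma r}\le1/2$. Then take $F$ such that $F+J_r(S)=S$ and such that $F$
contains $1,t,\dots,t^r$ for every variable $t$ of $S$. For $D=D_{ij}(t,r,d)$, Theorem
\ref{t.heis} (with $l\in M$) and \eqref{e.norms} give
\[
\norm{P_x'DP_y'}\norm\Theta\le p^hC^2\norm{P_\Lambda}^2c(F)^2\,2^{-(d+1)}.
\]
Finally, take $d$ so large that the right-hand side is less than $1/2$.

Let $\xi$ be any term of a backward orbit of $T$ of rate $2$. It is $\Lambda$-fixed.
Since $D$ commutes with $P_x'$ and $P_y'$, formula \eqref{e.power} gives
$DT^\nu=(P_x'DP_y')^\nu\Theta^\nu$. Therefore
\begin{equation}\label{e.vanish}
D_{ij}(t,r,d)\,\xi=0\qquad\text{for every variable $t$ of $S$.}
\end{equation}

\smallskip
\emph{Step 3: the support of $\xi$.}
The support $\Sigma\subset\widehat Z$ of $\xi$ is $\Lambda$-invariant. We claim:
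\begin{equation}\label{e.cross}
\text{if all entries of $\chi\in\Sigma$ vanish on $S_d$ and on $FO$, then $\chi=0$.}
\end{equation}
Suppose that $\chi\ne0$. Let $e>d$ be minimal such that some entry $\chi_{ab}$ does
not vanish on $Ss^e$. Conjugating by signed permutation matrices in $\Lambda$, we may
assume that $a\ne i$ and $b\ne j$. Conjugation by $e_{ai}(g)\in H$, $g\in S$, and by
$e_{jb}(-s^{e-d})\in L$ produces a character in $\Sigma$ whose $(i,j)$-entry is
\[
f\longmapsto\chi_{ij}(f)+\chi_{aj}(gf)+\chi_{ib}(s^{e-d}f)+\chi_{ab}(gs^{e-d}f).
\]
This functional vanishes on $Ss^\beta$ for $\beta<d$. At $f=f_0s^d$, $f_0\in S$, its
value is $\psi_0(f_0)+\psi(gf_0)$, where
\[
\psi_0(f_0):=\chi_{ib}(f_0s^e),\qquad\psi(f_0):=\chi_{ab}(f_0s^e).
\]
By \eqref{e.vanish} the functional $f_0\mapsto\psi_0(f_0)+\psi(gf_0)$ is never
$(t,r)$-leading. Lemma \ref{l.lead} shows that $\psi$ vanishes on $J_r(S)$. It also
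vanishes on $F$, so $\psi=0$. This contradiction proves \eqref{e.cross}.

\smallskip
\emph{Step 4: conclusion.}
Let $\zeta:=P_v\xi$. It lies in the closure of $\C[Z]\xi$, so its support is
contained in $\Sigma$. Let $z\in Z$. By \eqref{e.cross} and compactness there are
finite subgroups $Z_h\le U_{I^+K}(S_d)$ and $Z_v\le U_{I^+K}(FO)$ such that
$[Z_h](z-1)[Z_v]$ vanishes on $\Sigma$. Hence
\[
P_h(z-1)\zeta=P_h[Z_h](z-1)[Z_v]\zeta=0 .
\]
It follows that $P_hg\zeta=P_h\zeta$ for all $g\in HZ$. For $e\ge d$ let $P_{h,e}$ be
the projection of $HU_{I^+K}(S_e)$, which exists by Step 1. Then
$P_{h,e}\zeta=P_hP_{h,e}\zeta=P_h\zeta$. So $P_h\zeta$ is $Z$-fixed, and therefore
$\Theta\xi=P_\Lambda P_h\zeta$ is $Z$-fixed.

Apply this to the term $\xi=\xi_1$ of a backward orbit. Then $P_y\Theta\xi_1$ is
fixed by the group $ZG_y$, which is normalised by $G_x$. Consequently
$\xi_0=P_xP_y\Theta\xi_1$ is fixed by $N$, and Lemma \ref{l.crit} applies.
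\end{proof}

The group $N$ is not normalised by $\EL_A(\tilde S)$. A product of several of its
projections, however, can be made to commute with that group.

\begin{thm}{\bf (Absorbing Elements)}\label{t.abs}\\
Let $A,B$ be disjoint with $\abs A\ge2$ and $\abs B\ge3m+3$, and let $V$ be
$U_{AB}(\tilde S)$ or $U_{BA}(\tilde S)$. Then there is
$E\in\calA(\EL_B(\tilde S)V)$ that absorbs $V$ and commutes with $\EL_A(\tilde S)$.
It is a finite product of projections of rigid subgroups of $\EL_B(\tilde S)V$.
\end{thm}

\begin{proof}
By transposition we may assume that $V=U_{AB}(\tilde S)$. For $B'\subset B$ write
$V_{B'}:=U_{AB'}(\tilde S)$. Let $B=I\cup M\cup K$ be a partition into blocks of size
at least $m+1$. Let $N$ be as in Theorem \ref{t.N} and $P:=P_N$. Then $N=N_0V_0$,
where
\[
N_0:=\langle\EL_I(S),U_{IM}(S_d),G_y\rangle\le\EL_B(\tilde S),\qquad
V_0:=U_{AI}(S)U_{AM}(S_d)V_K,
\]
and $N_0$ normalises $V_0$. In any module the following assertions hold.
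\begin{itemize}
\item[1)] $P\xi$ is $V_K$-fixed.
\item[2)] If $\xi$ is $V_M$-fixed, then $P\xi$ is $V_MV_K$-fixed.
\item[3)] If $\xi$ is $V_IV_M$-fixed, then $P\xi$ is $V$-fixed.
\end{itemize}
Assertion 1) is clear. For 2) note that the commutators of $V_M$ with $N$ lie in
$V_K\le N$. So $V_M$ normalises $N$ and commutes with $P$.

To prove 3), let $g\in\EL_A(\tilde S)$ and put $V_0':=gV_0g^{-1}$ and
$P':=gPg^{-1}$. As $g$ commutes with $N_0$ and normalises $V_K$, the element $P'$ is
the projection of $N':=N_0V_0'$, and $V_K\le V'_0\le V$. By Lemma \ref{l.basic}\,b),
both $PP'$ and $P'P$ equal the projection of $N_0V_0V_0'$. Every element of $N$ or
$N'$ maps $\xi$ into $N_0V_K\xi$, and $N_0V_K\le N\cap N'$. Therefore
\[
P\xi=PP'\xi=P'P\xi=P'\xi .
\]
So $P\xi$ is fixed by all the groups $gV_0g^{-1}$. These generate $V$, because
$\abs A\ge2$.

Now fix a partition $B=B_1\cup B_2\cup B_3$ into blocks of size at least $m+1$. Let
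$P_1,P_2,P_3$ be the projections obtained for
\[
(I,M,K)=(B_2,B_3,B_1),\quad(B_3,B_1,B_2),\quad(B_1,B_2,B_3),
\]
respectively. By 1), 2) and 3), the element $E_0:=P_3P_2P_1$ satisfies $vE_0=E_0$ for
all $v\in V$. Hence $\check E_0v=\check E_0$, and $E:=\check E_0E_0$ absorbs the
normal subgroup $V$ of $\EL_B(\tilde S)V$.

For $g\in\EL_A(\tilde S)$ and $u\in\EL_B(\tilde S)V$ we have $gug^{-1}\in uV=Vu$.
So $g\check E_0g^{-1}$ acts like $\check E_0$ on $V$-fixed vectors, and
$\check E_0\,gug^{-1}=\check E_0u$. We conclude that
\[
gEg^{-1}=(g\check E_0g^{-1})(gE_0g^{-1})=\check E_0(gE_0g^{-1})=\check E_0E_0=E.
\qedhere
\]
\end{proof}

\section{Elementary Groups and Affine Actions}\label{s.el}

We can now carry out the induction step. In this section $\EL_I$ and $U_{IK}$,
written without an argument, are taken over $\tilde S$.

\begin{thm}\label{t.step}
If $S$ is $m$-rigid, then $\tilde S=S[s]$ is $(6m+7)$-rigid.
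\end{thm}

\begin{proof}
Let $\abs I\ge6m+7$. It suffices to show that $\EL_I$ is rigid, for the semidirect
products are then rigid by Theorem \ref{t.abs} and Lemma \ref{l.basic}\,b).

Partition $I=A\cup B$ with $\abs A\ge3m+3$ and $\abs B\ge3m+4$. Theorem \ref{t.abs},
with the roles of $A$ and $B$ exchanged, yields
\[
E_+\in\calA(\EL_AU_{AB}),\qquad E_-\in\calA(\EL_AU_{BA}).
\]
They absorb $U_{AB}$ and $U_{BA}$, respectively, and both commute with $\EL_B$. Put
$T_0:=E_-E_+$. By Lemma \ref{l.known}\,a) there is a finitely supported probability
measure $\mu$ on $\EL_B$ whose norm is at most $\lambda:=(4\norm{T_0})^{-1}$ in every
unitary representation without invariant vectors. Let $T:=T_0\mu$, and let
$(\xi_\nu)$ be a backward orbit of $T$ of rate $2$.

\smallskip
\emph{Step 1: all $\xi_\nu$ are fixed by $\EL_B$.}
Since $\mu$ commutes with $T_0$, the $\xi_\nu$ lie in the $\EL_B$-invariant space
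$W(T_0,2\norm\mu)$. Apply Lemma \ref{l.level} with $i,i',j\in B$ and $l\in A$, and
then Lemma \ref{l.known}\,b). They show that $\EL_B$ acts on this space through a
finite quotient $Q$. All norms on $\C[Q]$ are equivalent, so
$\mu^\nu-[Q]=O(\lambda^\nu)$ as operators on this space. Hence
\[
\xi_0-[Q]\xi_0=(\mu^\nu-[Q])\,T_0^\nu\xi_\nu=O(2^{-\nu}).
\]
So $\xi_0$ is $\EL_B$-fixed, and the same holds for every $\xi_\nu$. In particular
$\xi_\nu=E_-E_+\xi_{\nu+1}$, and $\xi_\nu$ is also fixed by $U_{BA}$.

\smallskip
\emph{Step 2: moving one index.}
Choose $b\in B$ and put $A':=A\cup\{b\}$ and $B':=B\setminus\{b\}$. Theorem
\ref{t.abs} yields
\[
E_+'\in\calA(\EL_{B'}U_{A'B'}),\qquad E_-'\in\calA(\EL_{B'}U_{B'A'}).
\]
They absorb $U_{A'B'}$ and $U_{B'A'}$, respectively, and both commute with
$\EL_{A'}$. Put $T':=E_-'E_+'$.

The vector $E_+\xi_{\nu+1}$ is fixed by $\EL_BU_{AB}$, which contains
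$\EL_{B'}U_{A'B'}$. So it is fixed by $E_+'$. Similarly $E'_-\xi_\nu=\xi_\nu$.
Therefore
\[
\xi_\nu=\Phi\,\xi_{\nu+1},\qquad\text{where}\quad\Phi:=(E_-'E_-)(E_+'E_+).
\]
Every element of $\EL_AU_{AB}$ has the form $ug$ with $u\in U_{AB'}$ and
$g\in\EL_{A'}$, and $E_+'ug=gE_+'$. Thus $E_+'E_+$ lies in the closure of
$\C[\EL_{A'}]E_+'$. Likewise $E_-'E_-$ lies in the closure of $\C[\EL_{A'}]E_-'$. It
follows that $\Phi$ commutes with $T'$ and that we can write
\[
\Phi=fT'+\Delta,\qquad f\in\C[\EL_{A'}],\quad\norm\Delta\le1/4 .
\]
Both $f$ and $\Delta$ commute with $T'$. Iterating
$\xi_\nu=fT'\xi_{\nu+1}+\Delta\xi_{\nu+1}$ gives
\[
\xi_\nu=T'\sum_{a\ge0}\Delta^af\,\xi_{\nu+1+a}.
\]
On the space of sequences with the norm $\sup_\nu2^{-\nu}\norm{\eta_\nu}$, define
$(\mathbf B\eta)_\nu:=\sum_a\Delta^af\eta_{\nu+1+a}$. This operator commutes with
$T'$ and has norm at most $4\norm f$. The sequence $\xi=(\xi_\nu)$ satisfies
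$\xi=T'\mathbf B\xi$, so $\xi=(T')^a\mathbf B^a\xi$ for all $a$. Hence every
$\xi_\nu$ lies in $W(T',4\norm f)$.

Apply Lemma \ref{l.level} with $i,i',j\in A'$ and $l\in B'$. We obtain an ideal $J$
of finite index in $\tilde S$, independent of the module and of the orbit, such that
the $\xi_\nu$ are fixed by $e_{ij}(J)$ for all $i,j\in A'$. They are also fixed by
$\EL_B$ and $U_{BA}$, and conjugating $U_{Ab}(J)$ by $\EL_B$ generates $U_{AB}(J)$.
So they are fixed by $e_{ij}(J)$ for all $i,j\in I$. By Lemma \ref{l.known}\,b) they
are fixed by a normal subgroup $\Gamma_0$ of finite index in $\EL_I$, which again is
independent of the module and of the orbit.

\smallskip
\emph{Step 3: a finite group.}
Let $Q_0:=\EL_I/\Gamma_0$. Every unitary representation of $\EL_I$ is contained in
the restriction of a unitary representation of $\Gamma$. So the quotient map extends
to a contractive homomorphism from $\calA(\EL_I)$ to $\C[Q_0]$ with its $C^*$-norm.
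On $\Gamma_0$-fixed vectors $T$ acts through its image $\bar T$.

Projections of rigid subgroups are mapped to orthogonal projections, so the images of
$E_\pm$ and $\mu$ are contractions. Let $\Pi_+$ and $\Pi_-$ be the averages over the
images of $U_{AB}$ and $U_{BA}$. These images generate $Q_0$, so
$\theta:=\norm{\Pi_-\Pi_+-[Q_0]}<1$. Since $E_\pm$ absorb the respective groups, we
get $\|\bar T^\nu-[Q_0]\|\le\theta^\nu$.

Choose $c\in(1,2]$ with $c\theta<1$. For a backward orbit of $T$ of rate $c$ we then
have
\[
\xi_0-[Q_0]\xi_0=(\bar T^\nu-[Q_0])\xi_\nu\longrightarrow0,
\]
so $\xi_0$ is fixed by $\EL_I$. By Lemma \ref{l.crit}, $\EL_I$ is rigid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Put $m_j:=6^j-2$, so that $m_1=4$ and $6m_j+7\le m_{j+1}$. By Proposition \ref{p.one}
and Theorem \ref{t.step}, the ring $\F[t_1,\dots,t_j]$ is $m_j$-rigid for
$1\le j\le k$. As $n\ge m_k$, the group $\Gamma$ is rigid. This holds for every $C$,
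with the number $\omega$ fixed in Section \ref{s.trans}. So $\Gamma$ has strong
property (T) with respect to $\calE_h$, and hence with respect to every subclass.
\end{proof}

The following consequence is obtained by an argument of \name{Lafforgue}
\cite{Laf09}. It applies in particular to isometric actions on non-reflexive spaces
of nontrivial type, which the results of \cite{Mim11,Opp} do not cover.

\begin{cor}\label{c.fix}
Let $R$ and $n$ be as in Theorem \ref{t.main}, and let $X$ have nontrivial type.
There is $\omega'>0$ such that every affine action of $\EL_n(R)$ on $X$ whose linear
part satisfies $\norm{\pi(g)}=O(e^{\omega'\ell(g)})$ has a fixed point.
\end{cor}

\begin{proof}
We may assume that $R$ is a polynomial ring and that $X$ is complex. Choose $h$ with
$X\in\calE_h$ and put $\omega':=\omega/2$. The cocycle of the action is
$O(\ell(g)e^{\omega'\ell(g)})$. Hence the associated linear representation on
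$X\oplus_2\C$ satisfies \eqref{e.growth} for some $C$. Since $\eps(P_\Gamma)=1$, the
projection $P_\Gamma$ maps the hyperplane $X\times\{1\}$ into itself, and its image
consists of fixed points.
\end{proof}

\begin{rem}
Two cases are not settled here. The first is that of small $n$: each new variable
uses auxiliary indices, and we do not know whether $n\ge3$ suffices. The second is
characteristic zero. Theorem \ref{t.N} uses that $S[s]$ is spanned by the products of
two smaller subrings, $S$ and $\F[s]$. The ring $\Z[s]$ has no decomposition of this
kind into subrings of Krull dimension one, and strong property (T) for $\SL_n(\Z[s])$
remains open.
\end{rem}

\end{document}
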